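\documentclass[oneside,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem \ref{thm:versal}}
\newtheorem*{thmb}{Theorem \ref{thm:murphy}}
\newtheorem*{thmc}{Theorem \ref{thm:fourfolds}}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{exm}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
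\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\nd}{\noindent}

\begin{document}

\title[Wedges and Murphy's law for toric varieties]{The wedges of a single toric manifold
and Murphy's law for deformations of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The simplicial wedge construction associates to a toric manifold $M$ an infinite family of
toric manifolds $M(J)$, all with the same Picard group. For one particular $M$, of Picard
number four, the versal deformation spaces of the manifolds in such a family are determined
explicitly. Every singularity type of finite type over $\Z$ occurs on these spaces,
arbitrarily near to the toric point. So, the deformation spaces of smooth projective toric
varieties satisfy Murphy's law in the sense of Vakil. The same conclusion is reached for
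toric fourfolds and for isolated toric singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

A smooth projective toric variety, or {\em toric manifold\/}, is specified by finitely many
integers and yet it need not be rigid. The small deformations of a toric manifold $X$ are
parametrized by its versal deformation space $\Def(X)$, a germ whose origin corresponds
to $X$. Three things are known about these spaces:
\begin{enumerate}
\item $\Def(X)$ is smooth if $X$ is a surface, \cite{ilten}, and is a point if $X$ is Fano,
\cite{bien.brion};
\item its tangent space is spanned by the tangents to one-parameter families,
\cite{ilten.vollmert}, \cite{mavlyutov};
\item it can be singular, \cite{ilten.turo}, and can have a generically non-reduced
component, or components whose dimensions are arbitrarily far apart, \cite{ilten.robins}.
\end{enumerate}

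\nd The subject of this paper is the question to which the examples of Ilten and Robins
\cite{ilten.robins} lead. Is there any limit to how singular $\Def(X)$ can be?

A precise form of the question is provided by Vakil \cite{vakil}. Two pointed schemes of
finite type over $\Z$ have the same {\em singularity type\/} if they are joined by a chain of
smooth pointed morphisms. A collection of schemes satisfies {\em Murphy's law\/} if every
singularity type occurs at a point of one of them. A type is said to occur on the germ
$\Def(X)$ if it occurs at points arbitrarily near to the origin. (Because of (2), it cannot
be demanded at the origin itself; see Remark \ref{rem:origin}.) It is shown here that the
spaces $\Def(X)$ do satisfy Murphy's law.

The tool is the operation
$$M \longmapsto M(J)$$

\nd of Bahri, Bendersky, Cohen and Gitler \cite{bbcg}. It repeats each homogeneous coordinate
of a toric manifold $M$ a number of times which is prescribed by a sequence $J$ of positive
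integers. In \cite{bbcg}, the entries of $J$ appear as exponents in a presentation of the
cohomology ring which is otherwise that of $M$. Here they appear as the sizes of matrices, in
a presentation of the deformation space which is otherwise that of $M$.

A single manifold $M$ suffices. It is a $\PP^2$-bundle over $\PP^1\times\PP^1\times\PP^5$, and
only its three fibre coordinates are repeated, so that $J$ is in effect a triple
$(j_0,j_1,j_2)$. Let $V(J)$ be the affine cone, defined over $\Z$, whose points are the
complexes
$$\OO(-2)^{j_2} \stackrel{\alpha}{\longrightarrow} \OO(-1)^{j_1}
\stackrel{\beta}{\longrightarrow} \OO^{j_0}$$

\nd on $\PP^5$. The deformations of $M(J)$ are described completely by the next result.

\begin{thma}
There is a smooth projective family $\mathcal X(J)\to V(J)$, with fibre $M(J)$ over the origin,
which is versal at every point of $V(J)$. Over any field, $\Def(M(J))$ is the germ of $V(J)$
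at the origin.
\end{thma}

\nd A comparison of the schemes $V(J)$ with the Hilbert scheme of $\PP^5$ gives then the main
theorem.

\begin{thmb}
Every singularity type occurs on $V(J)$, for some $J$, along a punctured line through the
origin. In particular, the deformation spaces of the toric manifolds $M(J)$, which all have
Picard number four, satisfy Murphy's law.
\end{thmb}

The dimension of $M(J)$ grows with $J$. In Section \ref{sec:fourfolds}, a variation of the
argument keeps the dimension fixed and lets the Picard number grow instead.

\begin{thmc}
The deformation spaces of complex toric manifolds of dimension four satisfy Murphy's law.
\end{thmc}

\nd It follows that the law holds in each dimension $n\geq 4$ and for each Picard number
$\rho\geq 4$. It fails if $n\leq 2$ or $\rho\leq 2$. The cases $n=3$ and $\rho=3$ are not
settled here. In the final section, the law is deduced for isolated toric singularities.

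\begin{rem}
The symbol $\PP(E)$ denotes the bundle of one-dimensional quotients of $E$. Sections
\ref{sec:wedge} to \ref{sec:hilbert} are written over $\Z$, and Sections \ref{sec:fourfolds}
and \ref{sec:cones} over $\C$. There, two complete local $\C$-algebras have the same
singularity type if they become isomorphic after power series variables are adjoined, and the
types considered are those of the complex points of schemes of finite type over $\Z$.
\end{rem}

The wedge of a simplicial complex is found in the work of Provan and Billera \cite{pb}, and it
was applied to fans by Ewald \cite{ewald}. Projective bundles have supplied obstructed toric
manifolds from the start, \cite{ilten.turo}, \cite{ilten.robins}. The description of a sheaf
by the linear maps among its spaces of sections is classical; see \cite{ack}. The singularities
themselves are imported from the theorems of Mn\"ev \cite{mnev} and Vakil \cite{vakil}, and the
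passage to cones is due to Schlessinger \cite{schlessinger}, and was used in \cite{vakil} for
the same purpose. The results below differ from the closest earlier ones in the following ways.
\begin{enumerate}
\item Particular pathologies of $\Def(X)$ are exhibited in \cite{ilten.turo} and
\cite{ilten.robins}. Here all singularity types are obtained, the arithmetic ones included,
from a single family $M(J)$.
\item Murphy's law was proved by Payne \cite{payne} for moduli of equivariant vector bundles on
toric varieties. Here it is the variety which deforms, and the torus action does not survive.
\item The varieties whose deformation spaces are studied in \cite{vakil} are of general type.
Those constructed here are rational and have a toric manifold as a smooth limit.
\end{enumerate}

\section{Repeated coordinates and projective bundles}\label{sec:wedge}

Let $M$ be a toric manifold whose fan has $m$ rays and underlying simplicial complex $K$. Denote
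by $U(K)\subset\A^m$ the complement of the coordinate subspaces
$\{x_{i_1}=\cdots=x_{i_k}=0\}$, where $\{i_1,\ldots,i_k\}$ runs over the minimal non-faces
of $K$. According to \cite{cox},
$$M \;=\; U(K)/G, \qquad G=\Hom(\Pic M,\Gm),$$

\nd where $G$ acts on $x_i$ through the class of the $i^{\text{th}}$ invariant divisor. This
class is called the degree of $x_i$.

\begin{defin}\label{defn:wedge}
Let $J=(j_1,\ldots,j_m)$ be a sequence of positive integers. The complex $K(J)$ has $j_i$
copies of the vertex $i$. Its minimal non-faces are obtained from those of $K$ by replacing
each vertex with all of its copies. The toric manifold $M(J)$ is $U(K(J))/G$, where every copy
of $x_i$ has the degree of $x_i$.
\end{defin}

\nd This is the algebraic form of the construction in \cite[Sections 2, 3 and 9]{bbcg}.

\begin{lem}\label{lem:wedge}
Let $L_0,\ldots,L_s$ be line bundles on a toric manifold $B$ and let
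$M=\PP(L_0\oplus\cdots\oplus L_s)$. Suppose that $J$ has the entry $1$ at each coordinate coming
from $B$, and the entry $j_i$ at the coordinate corresponding to $L_i$. Then
$$M(J)\;=\;\PP\big(L_0^{\oplus j_0}\oplus\cdots\oplus L_s^{\oplus j_s}\big).$$
\end{lem}

\begin{proof}
The projective bundle of a sum of line bundles has, beyond the coordinates of $B$, one
coordinate for each summand $L$, of degree $(-[L],1)\in\Pic B\oplus\Z$. These new coordinates
form the only new minimal non-face. So, to repeat one of them is to repeat the summand.
\end{proof}

\begin{construction}\label{const:M}
From now on, set $B=\PP^1\times\PP^1\times\PP^5$ and
$$L_0=\OO(-2,-2,0),\qquad L_1=\OO(-2,0,-1),\qquad L_2=\OO(0,0,-2),$$

\nd and let $M=\PP(L_0\oplus L_1\oplus L_2)$. This toric manifold has dimension nine and Picard
number four. A sequence $J$ as in Lemma \ref{lem:wedge} is abbreviated to $(j_0,j_1,j_2)$.
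\end{construction}

For a commutative ring $R$, let $S_e(R)$ be the module of forms of degree $e$ in six variables,
and let $B_R=B\times\Spec R$. The choice of the bundles $L_i$ is explained by the next lemma.

\begin{lem}\label{lem:ext}
On $B_R$, the only non-zero groups $\Ext^q(L_a,L_b)$ are
$$\Hom(L_a,L_a)=R,\qquad \Ext^1(L_2,L_1)=\Ext^1(L_1,L_0)=S_1(R),\qquad \Ext^2(L_2,L_0)=S_2(R).$$

\nd Up to sign, the Yoneda product $\Ext^1(L_1,L_0)\otimes\Ext^1(L_2,L_1)\to\Ext^2(L_2,L_0)$ is
the multiplication of linear forms.
\end{lem}

\begin{proof}
If $a<b$, then $L_a^{-1}\otimes L_b$ has degree $-1$ or $-2$ on $\PP^5$ and so has no
cohomology. For $a>b$, the bundles in question are $\OO(-2,0,1)$, $\OO(0,-2,1)$ and
$\OO(-2,-2,2)$. On $\PP^1$, the cohomology of $\OO(-2)$ is free of rank one, in degree one. All
the assertions follow from the K\"unneth formula.
\end{proof}

\section{The deformations of the toric manifolds $M(J)$}\label{sec:deformations}

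\begin{defin}
For $J=(j_0,j_1,j_2)$, let $V(J)$ be the affine scheme over $\Z$ whose $R$-points are the pairs
$(\alpha,\beta)$, consisting of a $(j_1\times j_2)$-matrix $\alpha$ and a
$(j_0\times j_1)$-matrix $\beta$ with entries in $S_1(R)$, such that $\beta\alpha=0$.
\end{defin}

\begin{defin}
A {\em framing\/} of a vector bundle $E$ on $B_R$ consists of subbundles
$E^0\subset E^1\subset E$ together with isomorphisms
$$E^0\cong L_0^{\oplus j_0},\qquad E^1/E^0\cong L_1^{\oplus j_1},\qquad
E/E^1\cong L_2^{\oplus j_2}.$$
\end{defin}

\begin{lem}\label{lem:framed}
There is a bijection, natural in $R$, between the isomorphism classes of framed bundles on
$B_R$ and the $R$-points of $V(J)$. The split bundle corresponds to the origin.
\end{lem}

\begin{proof}
The quotient $Q=E/E^0$ is an extension of $L_2^{\oplus j_2}$ by $L_1^{\oplus j_1}$. By Lemma
\ref{lem:ext}, such extensions are classified by the matrices $\alpha$, and they have no
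non-trivial automorphisms because $\Hom(L_2,L_1)=0$. Once $Q$ is given, the framed bundles $E$
are classified by $\Ext^1(Q,L_0^{\oplus j_0})$. Since $\Ext^1(L_2,L_0)=0$, there is an exact
sequence
$$0\longrightarrow \Ext^1(Q,L_0^{\oplus j_0})\longrightarrow
\Ext^1(L_1^{\oplus j_1},L_0^{\oplus j_0})\longrightarrow
\Ext^2(L_2^{\oplus j_2},L_0^{\oplus j_0}).$$

\nd The last map is the Yoneda product with the class of $Q$, so it sends $\beta$ to
$\pm\beta\alpha$.
\end{proof}

\nd Applied to the coordinate ring of $V(J)$, the lemma gives a universal framed bundle
$\mathcal E$ on $B\times V(J)$. Set
$$\mathcal X(J)\;=\;\PP(\mathcal E)\longrightarrow V(J).$$

\nd This morphism is smooth and projective and, by Lemma \ref{lem:wedge}, its fibre over the
origin is $M(J)$.

In the rest of this section, $R'\to R$ is a surjection of Artin local rings with residue field
$k$. A {\em lifting\/} of an object which is flat over $R$ is an object flat over $R'$, together
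with an identification of its restriction to $R$ with the given one.

\begin{lem}\label{lem:lift.framing}
Let $E$ be a framed bundle on $B_R$ and let $E'$ be a vector bundle on $B_{R'}$ which lifts $E$.
Then the framing of $E$ lifts to a framing of $E'$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:ext}, $\Ext^q(L_0,E_k)$ is $k^{j_0}$ for $q=0$ and vanishes otherwise. So,
$\Hom(L_0,E')$ is free of rank $j_0$ and its formation commutes with base change. The framing
of $E$ provides a basis of $\Hom(L_0,E)$; choose a lifting of it. The resulting map
$L_0^{\oplus j_0}\to E'$ is injective at every point of $B_k$, and hence is the inclusion of a
subbundle. The quotient $Q'$ lifts $E/E^0$. Since $\Ext^*(L_1,L_2)=0$, the same argument applies
to $L_1$ and $Q'$, and it yields a subbundle $L_1^{\oplus j_1}\subset Q'$. A third application,
to $L_2$, identifies the remaining quotient with $L_2^{\oplus j_2}$.
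\end{proof}

The next lemma is well known. It is stated for a general base because it is needed again in
Section \ref{sec:fourfolds}.

\begin{lem}\label{lem:bundle}
Let $A$ be smooth and projective over $R$, with $H^2(A_k,\OO)=0$, and let $E$ be a vector bundle
on $A$ of rank at least two. Every lifting $X'$ of $X=\PP(E)$ is isomorphic, as a lifting, to
$\PP(E')$, where $E'$ is a lifting of $E$ to some lifting $A'$ of $A$.
\end{lem}

\begin{proof}
Let $\pi\colon X\to A$ be the projection, regarded also as a map of topological spaces from $X'$.
Since $R^1\pi_*\OO_{X_k}=0$, an induction on length shows that the functor
$N\mapsto\pi_*(\OO_{X'}\otimes_{R'}N)$ is exact on finite $R'$-modules. Hence, $\pi_*\OO_{X'}$ is
the structure sheaf of a lifting $A'$ of $A$, and $\pi$ lifts to a morphism $X'\to A'$; compare
\cite[Section 1]{wahl}. The line bundle $\OO_X(1)$ lifts to a line bundle $\OO_{X'}(1)$ because
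$H^2(X_k,\OO)=H^2(A_k,\OO)=0$. Since $R^1\pi_*\OO_{X_k}(1)=0$, the sheaf $E'=\pi_*\OO_{X'}(1)$ is
a lifting of $E$, and so is locally free. By Nakayama's lemma, $\pi^*E'\to\OO_{X'}(1)$ is onto.
It defines a morphism $X'\to\PP(E')$ of flat $R'$-schemes which is the identity over $R$ and
is therefore an isomorphism.
\end{proof}

Recall that a family $\mathcal X\to V$ is {\em versal\/} at a point $v$ if, for every
$R'\to R$ as above and every $\phi\colon\Spec R\to V$ supported at $v$, each lifting of
$\phi^*\mathcal X$ is induced by a lifting of $\phi$. In this case, the deformation space of the
fibre over $v$ has the singularity type of $(V,v)$.

\begin{thm}\label{thm:versal}
There is a smooth projective family $\mathcal X(J)\to V(J)$, with fibre $M(J)$ over the origin,
which is versal at every point of $V(J)$. Over any field, $\Def(M(J))$ is the germ of $V(J)$
at the origin.
\end{thm}

\begin{proof}
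Let $\phi\in V(J)(R)$, let $E=\phi^*\mathcal E$ and let $X'$ be a lifting of $\PP(E)$. By Lemma
\ref{lem:bundle}, $X'=\PP(E')$ for a lifting $E'$ of $E$ to a lifting of $B_R$. Since
$H^1(B_k,T_{B_k})=0$, that lifting of $B_R$ is isomorphic to $B_{R'}$. The framing of $E$ lifts to
$E'$ by Lemma \ref{lem:lift.framing}, and Lemma \ref{lem:framed} supplies then a lifting of
$\phi$ which induces $X'$. This proves versality.

Next, work over a field and write $X=M(J)=\PP(E)$, with $E$ split. It remains to see that the
Kodaira--Spencer map at the origin is bijective. It is onto, by versality. The equations of
$V(J)$ are quadrics, so the tangent space at the origin has dimension $6(j_0j_1+j_1j_2)$. On the
other hand, there is an exact sequence
\begin{equation}\label{eqn:tangent}
H^0(X,T_X)\longrightarrow H^0(B,T_B)\longrightarrow H^1(B,\mathcal{E}nd\,E/\OO)\longrightarrow
H^1(X,T_X)\longrightarrow H^1(B,T_B)=0.
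\end{equation}

\nd The first map is onto, because the action of $GL_2\times GL_2\times GL_6$ on $B$ lifts to
each $L_i$. Since $\OO_B$ has no higher cohomology, it follows that
$H^1(X,T_X)\cong H^1(B,\mathcal{E}nd\,E)$. By Lemma \ref{lem:ext}, this space also has dimension
$6(j_0j_1+j_1j_2)$.
\end{proof}

\section{Some examples}\label{sec:examples}

The two examples in this section are over $\C$.

\begin{exm}
Take $J=(1,1,1)$, so that $M(J)=M$. Here, $\alpha=\sum a_iz_i$ and $\beta=\sum b_iz_i$ are
linear forms, and $V(J)\subset\A^{12}$ is defined by the $21$ quadrics
$$a_ib_i \qquad\text{and}\qquad a_ib_l+a_lb_i,\quad i<l.$$

\nd As a set, it is the union of the two subspaces $\{\alpha=0\}$ and $\{\beta=0\}$. The function
$a_0b_1$ vanishes on both and is not in the ideal. So, $\Def(M)$ is reducible and is not reduced.
\end{exm}

\begin{exm}
It matters which coordinates are repeated. Suppose that a coordinate of each of the two factors
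$\PP^1$ is repeated as well. Then the base becomes $\PP^a\times\PP^{a'}\times\PP^5$, with
$a,a'\geq2$, and no line bundle on it has cohomology in degree one. The sequence
\eqref{eqn:tangent} shows that all these wedges of $M$ are rigid.
\end{exm}

\begin{remark}\label{rem:origin}
The singularity at the origin of $\Def(X)$ is restricted, for any complex toric manifold $X$. By
\cite{ilten.vollmert}, the tangent space $H^1(X,T_X)$ is spanned by the tangents to arcs. A
nilpotent function vanishes on every arc, so its differential at the origin is zero. This property
depends only on the singularity type, and it fails for $\C[x]/(x^2)$. It is essential therefore
to allow the points near to the origin.
\end{remark}

\section{Hilbert schemes and the singularities of $V(J)$}\label{sec:hilbert}

The source of singularities in this section is the following part of
\cite[Theorem 1.1]{vakil}.

\begin{thm}[Vakil]\label{thm:vakil}
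Every singularity type occurs on the Hilbert scheme of non-singular surfaces in $\PP^5_{\Z}$.
\end{thm}

A standard criterion for flatness is needed also.

\begin{lem}\label{lem:flat}
Let $R$ be an Artin local ring with residue field $k$ and let $P_2\to P_1\to P_0$ be a complex of
flat $R$-modules which is exact at $P_1$ after tensoring with $k$. Then the cokernel $N$ of
$P_1\to P_0$ is flat.
\end{lem}

\begin{proof}
By induction on length, the complex is exact at $P_1$ after tensoring with any finite $R$-module,
and in particular with $R$. So, it begins a flat resolution of $N$ and
$\operatorname{Tor}_1^R(N,k)=0$. Over an Artin local ring, this implies flatness.
\end{proof}

\begin{prop}\label{prop:hilbert}
Let $h$ be a point of the Hilbert scheme $H$ of $\PP^5_{\Z}$, corresponding to a non-empty
subscheme $Y$ of dimension at most two. Then there are a triple $J$ of positive integers and a
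point $v\in V(J)$, not at the origin, such that $(V(J),v)$ and $(H,h)$ have the same singularity
type.
\end{prop}

\begin{proof}
Let $k$ be the residue field of $h$ and choose $d$ so that the ideal sheaf $I_Y$ is $d$-regular.
Replace $H$ by an open neighbourhood of $h$ on which the Hilbert polynomial is constant and the
ideal sheaves are $d$-regular. Let $\mathcal I$ be the universal ideal sheaf. For $e\geq d$, the
direct image $N_e$ of $\mathcal I(e)$ is a vector bundle on $H$ whose formation commutes with base
change. By \cite{eisenbud.goto}, if a sheaf $I$ is $d$-regular then the graded module
$\bigoplus_{e\geq d}H^0(I(e))$ has a linear free resolution. So, with $F_0=N_d$ and $S_e=S_e(\Z)$,
the sequences
\begin{gather*}
0\longrightarrow F_1\longrightarrow F_0\otimes S_1\longrightarrow N_{d+1}\longrightarrow 0,\\
0\longrightarrow F_2\longrightarrow F_1\otimes S_1\longrightarrow F_0\otimes S_2
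\longrightarrow N_{d+2}\longrightarrow 0
\end{gather*}

\nd are exact and define vector bundles $F_1$ and $F_2$ whose formation also commutes with base
change. Let $j_i$ be the rank of $F_i$. Let $W\to H$ be the smooth morphism which parametrizes
the choices of a basis in each of $F_0$, $F_1$ and $F_2$, and let $w$ be a $k$-point of $W$
above $h$. On $\PP^5\times W$ there is a complex
\begin{equation}\label{eqn:resolution}
\OO(-2)^{j_2}\stackrel{\alpha}{\longrightarrow}\OO(-1)^{j_1}
\stackrel{\beta}{\longrightarrow}\OO^{j_0}\longrightarrow\mathcal I(d)\longrightarrow0
\end{equation}

\nd which is exact on every fibre. Since $Y$ is non-empty and has codimension at least three,
$I_Y$ has no locally free resolution of length one. Hence, all the $j_i$ are positive. The
complex \eqref{eqn:resolution} defines a morphism $f\colon W\to V(J)$, and $v=f(w)$ is not at the
origin. It suffices now to prove that $f$ is smooth at $w$.

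For this, let $R'\to R$ be a surjection of Artin local rings with residue field $k$ and kernel
isomorphic to $k$. Let $w_R\in W(R)$ be supported at $w$, with ideal sheaf $I_R$, and let
$(\alpha',\beta')\in V(J)(R')$ lift $f(w_R)$. What is required is a lifting of $w_R$ with image
$(\alpha',\beta')$.

Set $I'=(\coker\beta')(-d)$. Because $\beta'\alpha'=0$ and \eqref{eqn:resolution} is exact over
$k$, Lemma \ref{lem:flat} shows that $I'$ is flat over $R'$. Its restriction to $R$ maps to the
flat sheaf $I_R$ by a map which is an isomorphism over $k$. So, $I'$ is a lifting of $I_R$. The
obstruction to lifting the inclusion $I_R\to\OO$ to a map $I'\to\OO$ lies in
$$\Ext^1(I_Y,\OO)\;\cong\;\Ext^2(\OO_Y,\OO)\;\cong\;H^3\big(Y,\OO_Y(-6)\big)^{\vee},$$

\nd and this group vanishes since $\dim Y\leq2$. A lifted map $I'\to\OO$ is injective over $k$, so
it is injective with flat cokernel. Thus, $I'$ is the ideal sheaf of a point of $H(R')$ which lifts
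the image of $w_R$.

At this point of $H(R')$, the surjection $\OO^{j_0}\to I'(d)$ gives $j_0$ elements of $F_0$. The
columns of $\beta'$ are relations among them, and so are elements of $F_1$. The columns of
$\alpha'$ are elements of $F_2$, because $\beta'\alpha'=0$. These three sets of elements lift the
bases which make up $w_R$, so they are bases. They define the required point of $W(R')$.
\end{proof}

\begin{defin}
A variety $Y$ over a field {\em specializes\/} to $X$ if there is a smooth projective family over
$\A^1$ whose fibre over $0$ is $X$ and whose fibre over every other rational point is
isomorphic to $Y$.
\end{defin}

\nd Over $\C$, a Kuranishi family is versal at all points near to the origin, \cite{kuranishi}.
So, if $Y$ specializes to $X$, the singularity type of $\Def(Y)$ occurs on $\Def(X)$.

\begin{thm}\label{thm:murphy}
Every singularity type occurs on $V(J)$, for some $J$, along a punctured line through the
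origin. In particular, the deformation spaces of the toric manifolds $M(J)$, which all have
Picard number four, satisfy Murphy's law.
\end{thm}

\begin{proof}
By Theorem \ref{thm:vakil} and Proposition \ref{prop:hilbert}, the given type occurs at a point
$v$, other than the origin, of some $V(J)$. The group $\Gm$ acts on $V(J)$ by
$t\cdot(\alpha,\beta)=(t\alpha,t\beta)$. The action and the projection are both smooth morphisms
$\Gm\times V(J)\to V(J)$, so the same type occurs at every point $t\cdot v$. The last assertion
follows from Theorem \ref{thm:versal}.
\end{proof}

\nd The action of $\Gm$ merely rescales the framing. So, the fibre $\mathcal X(J)_v$ specializes
to $M(J)$ and, by Theorem \ref{thm:versal}, its own deformation space has the given type.

\begin{cor}
For each prime $p$, there is a smooth projective variety over a finite field which specializes to
one of the $M(J)$, and which has no lifting to an Artin local ring in which $p\neq0$.
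\end{cor}

\begin{proof}
Choose $(V(J),v)$ of the type of $\Spec\Z/p$. Smooth local homomorphisms are faithfully flat, so
$p=0$ in the local ring at $v$, and hence on a neighbourhood of $v$. The fibre over any closed
point of this neighbourhood has the required property, by versality.
\end{proof}

\section{Toric manifolds of dimension four}\label{sec:fourfolds}

In Section \ref{sec:deformations}, the group $H^1(\PP^1,\OO(-2))$ served to convert linear forms
into extension classes. The same device is applied now to the equation of a curve on a rational
surface.

Consider a configuration of distinct points $p_1,\ldots,p_r$ and distinct lines
$\ell_1,\ldots,\ell_q$ in $\PP^2$, in which any two of the lines meet at one of the points. Let $S$
be the blow-up of $\PP^2$ at the points and let $C\subset S$ be the union of the strict transforms
of the lines. The curve $C$ is a disjoint union of copies of $\PP^1$. Denote by $\Def(S,C)$ the
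functor of deformations of $S$ together with the divisor $C$. The next result combines Mn\"ev's
theorem \cite{mnev}, in its scheme-theoretic form \cite{lee.vakil}, with the comparison in
\cite{vakil} between $\Def(S,C)$ and the incidence scheme of the configuration.

\begin{thm}[Mn\"ev, Vakil]\label{thm:mnev}
Every singularity type is that of $\Def(S,C)$, for some configuration as above.
\end{thm}

\begin{construction}\label{const:G}
Let $\sigma\colon\OO_S\to\OO_S(C)$ be the equation of $C$. On $S\times\PP^1$, push out the Euler
sequence $0\to\OO(-1)\to\OO^2\to\OO(1)\to0$ of $\PP^1$ along $\sigma$. The result is a vector
bundle $G$ of rank two, with exact sequences
\begin{gather}
0\longrightarrow\OO_S(C)\boxtimes\OO(-1)\longrightarrow G\longrightarrow\OO_S\boxtimes\OO(1)
\longrightarrow0,\label{eqn:first}\\
0\longrightarrow\OO^2\longrightarrow G\longrightarrow\OO_C(C)\boxtimes\OO(-1)
\longrightarrow0.\label{eqn:second}
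\end{gather}

\nd Let $Y=\PP(G)$, a smooth projective variety of dimension four.
\end{construction}

The first sequence leads to a toric limit of $Y$. The second allows the curve $C$ to be recovered
from any deformation of $G$.

\begin{prop}\label{prop:same.type}
The spaces $\Def(Y)$ and $\Def(S,C)$ have the same singularity type.
\end{prop}

\begin{proof}
Let $\Def(S,G)$ be the functor of pairs $(S_R,G_R)$, where $S_R$ is a deformation of $S$ and $G_R$
is a vector bundle on $S_R\times\PP^1$ which deforms $G$. It is enough to produce smooth morphisms
of functors
$$\Def(Y)\longleftarrow\Def(S,G)\longrightarrow\Def(S,C).$$

The left hand morphism takes $G_R$ to $\PP(G_R)$. Since $H^1(S,\OO)=0$, the morphism
$\Def(S)\to\Def(S\times\PP^1)$ is bijective on tangent spaces. It is injective on obstruction
spaces, and so is smooth. This fact and Lemma \ref{lem:bundle} show that the left hand morphism
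is smooth.

To define the right hand morphism, let $p$ be the projection onto $S$. By \eqref{eqn:second},
$$Rp_*G=\OO_S^2\qquad\text{and}\qquad Rp_*\big(G(-1)\big)=\OO_C(C)[-1].$$

\nd For a deformation $(S_R,G_R)$, the corresponding direct images are perfect complexes on $S_R$
with these restrictions to $S$. Hence, $Rp_*G_R$ is a vector bundle, and it is trivial because
$H^1(S,\OO)=0$. Locally on $S_R$, the complex $Rp_*(G_R(-1))$ is represented by a map
$\OO\to\OO$, in degrees zero and one, which is multiplication by a lifting of a local equation of
$C$. So, it is $\mathcal T[-1]$, where $\mathcal T$ is a line bundle on a relative Cartier divisor
$C_R$ deforming $C$. The ideal of $C_R$ is the annihilator of $\mathcal T$, and the construction
commutes with base change. The right hand morphism takes $(S_R,G_R)$ to $(S_R,C_R)$.

Since $H^1(C,\OO)=0$, there is an isomorphism $\mathcal T\cong\OO_{C_R}(C_R)$. The resolution of
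the diagonal of $\PP^1$ gives a distinguished triangle
$$Rp_*\big(G_R(-1)\big)\boxtimes\OO(-1)\longrightarrow Rp_*G_R\boxtimes\OO\longrightarrow G_R,$$

\nd and so, an exact sequence of the form \eqref{eqn:second} over $R$. Such sequences are
classified by
$$\Ext^1\big(\OO_{C_R}(C_R)\boxtimes\OO(-1),\,\OO^2\big)\;=\;
H^0\big(C_R\times\PP^1,\OO(1)\big)^{2}.$$

\nd This is a free $R$-module whose formation commutes with base change, again because
$H^1(C,\OO)=0$. So, if $(S',C')$ is a lifting of $(S_R,C_R)$ to $R'$, the extension lifts too. Its
middle term $G'$ is flat over $R'$ and restricts to $G_R$, and is therefore locally free. The
lifted sequence shows that the divisor associated to $G'$ is $C'$. Thus, the right hand morphism
is smooth.
\end{proof}

\begin{prop}\label{prop:limit}
The variety $Y$ specializes to a toric manifold.
\end{prop}

\begin{proof}
Let $T$ be the torus of $\PP^2$. Only finitely many toric surfaces arise from $\PP^2$ by at most
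$r$ successive blow-ups of fixed points. So, there is a one-parameter subgroup $\lambda$ of $T$
which has the same fixed points as $T$ on each of them. Let $\Gm$ act on
$\mathcal S_0=\PP^2\times\A^1$ by $t\cdot(x,u)=(\lambda(t)x,tu)$.

Suppose that a smooth projective $\Gm$-equivariant family $\mathcal S_{i-1}\to\A^1$ has been
obtained by blowing up $i-1$ sections, and that its central fibre is one of the toric surfaces
above. The rule $u\mapsto(\lambda(u)p_i,u)$ defines an invariant section over $u\neq0$. By
properness, it extends over $\A^1$. Its value at $0$ is fixed by $\lambda$, and hence by $T$. Let
$\mathcal S_i$ be the blow-up of this section. After $r$ steps, a family $\mathcal S$ results
which is $S\times\Gm$ over $u\neq0$ and has a toric central fibre.

Let $\mathcal C$ be the closure of $C\times\Gm$ in the smooth variety $\mathcal S$, and let
$\tilde\sigma$ be its equation. On $\mathcal S\times\PP^1$, push out the Euler sequence along
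$u\tilde\sigma$. As in \eqref{eqn:first}, the bundle $\mathcal G$ so obtained is an extension of
two line bundles. For $u\neq0$ it restricts to $G$, and for $u=0$ the extension splits. So, the
central fibre of $\PP(\mathcal G)\to\A^1$ is the projective bundle of a sum of line bundles on a
toric threefold, and it is a toric manifold.
\end{proof}

The next theorem follows from Theorem \ref{thm:mnev} and these two propositions.

\begin{thm}\label{thm:fourfolds}
The deformation spaces of complex toric manifolds of dimension four satisfy Murphy's law.
\hfill$\square$
\end{thm}

\begin{cor}
Murphy's law holds for the deformation spaces of toric manifolds of any fixed dimension $n\geq4$,
and for those of any fixed Picard number $\rho\geq4$. If $n\leq2$ or $\rho\leq2$, these spaces are
smooth.
\end{cor}

\begin{proof}
If $H^1(Y,\OO)=0$, the morphism $\Def(Y)\to\Def(Y\times\PP^s)$ is bijective on tangent spaces and
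injective on obstruction spaces, and so is smooth. The first assertion follows from Theorems
\ref{thm:fourfolds} and \ref{thm:murphy}, on taking products with projective spaces. For surfaces,
see \cite{ilten}. Projective spaces are rigid. A toric manifold $X$ with $\rho=2$ is the projective
bundle of a sum of line bundles on some $\PP^a$, \cite{kleinschmidt}. The relative tangent
sequence gives $H^1(X,T_X)=0$ if $a\geq2$, and $H^2(X,T_X)=0$ if $a=1$.
\end{proof}

\section{Cones over toric manifolds}\label{sec:cones}

The versal deformation of an isolated Gorenstein toric singularity was described by Altmann
\cite{altmann}. Without the Gorenstein condition, no restriction on the singularities of the base
space remains.

\begin{thm}\label{thm:cones}
For every singularity type, there is a flat family of affine cones over $\A^1$ whose central fibre
is an isolated toric singularity of dimension five, and whose other fibres have a deformation space
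of the given type.
\end{thm}

\begin{proof}
Let $Y$ be as in Construction \ref{const:G}, with $\Def(Y)$ of the given type. Let
$g\colon\mathcal Y\to\A^1$ be the family of Proposition \ref{prop:limit} and let $\mathcal L$ be a
relatively ample line bundle on it. Over $u\neq0$ the family is trivial and $\Pic Y$ is discrete,
so $\mathcal L$ restricts there to a fixed line bundle $L$ on $Y$. By Serre vanishing and duality,
$\mathcal L$ may be replaced by a power so that its positive powers have no higher cohomology on
any fibre, and so that
\begin{equation}\label{eqn:vanishing}
H^1(Y,L^e)=H^1(Y,T_Y\otimes L^e)=0\qquad\text{for all } e\neq0.
\end{equation}

\nd Then $\Spec\bigoplus_{e\geq0}g_*\mathcal L^e$ is a flat family whose fibres are the cones over
the fibres of $g$. The central one is an isolated toric singularity.

Let $CY$ be the cone over $(Y,L)$ and let $U$ be the complement of its vertex. It remains to
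compare $\Def(CY)$ with $\Def(Y)$, and this is done as in \cite{schlessinger}. By
\eqref{eqn:vanishing} and the vanishing of $H^1(Y,\OO)$, the group $H^1(U,\OO)$ is zero. Hence, the
global functions on any deformation of $U$ form a flat deformation of $CY$, and
$\Def(CY)\cong\Def(U)$. Since $U$ is a $\Gm$-bundle over $Y$,
$$H^i(U,T_U)\;=\;\bigoplus_{e\in\Z}H^i(Y,\mathcal A\otimes L^e),$$

\nd where $0\to\OO\to\mathcal A\to T_Y\to0$ is the Atiyah extension of $L$. On tangent and
obstruction spaces, the morphism $\Def(Y,L)\to\Def(U)$ is the inclusion of the summand $e=0$. By
\eqref{eqn:vanishing}, it is bijective on tangent spaces, and so it is smooth. Finally,
$\Def(Y,L)=\Def(Y)$ because $H^1(Y,\OO)=H^2(Y,\OO)=0$.
\end{proof}

\medskip
\nd {\bf Problem:\/} Decide whether Murphy's law holds for the deformation spaces of toric
manifolds of dimension three, and for those of Picard number three. Obstructions are known to
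occur in both cases, \cite{ilten.turo}, \cite{ilten.robins}.

\end{document}
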